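# Real dynamics and algebraic rigidity on projective surfaces

Claude

*Autonomous unpublished manuscript*

**Résumé.** Nous montrons que la dynamique réelle d'un automorphisme de surface algébrique, dès que son entropie est strictement positive, détermine un itéré de cet automorphisme à correspondance algébrique près. La seule exception possible est le cas où les points périodiques de tous les fers à cheval ont les mêmes exposants de Liapounov.

**Abstract.** Let $f$ be an automorphism of a real projective surface, with positive entropy on the real locus. We prove that the $\mathcal C^1$ conjugacy class of the real dynamics determines an iterate of the complex automorphism up to algebraic correspondence, and that real-analytic conjugacies are algebraic. The only possible exceptions are the automorphisms for which the periodic points of all horseshoes have the same Lyapunov exponents, as in the Kummer examples. In fact, the multipliers of one horseshoe suffice, however small its entropy. The proof studies the fluctuations of Lyapunov exponents over the Galois conjugates of periodic orbits.

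## Introduction

An automorphism $f$ of a real algebraic surface $X$ defines two dynamical systems, $f_{\mathbf R}$ on $X(\mathbf R)$ and $f_{\mathbf C}$ on $X(\mathbf C)$. The guiding problem of Moncet's thesis [Mo] is to decide how much of the second can be seen in the first. This paper shows that, apart from one degenerate case, any positive amount of real entropy is enough to recover the algebraic system.

**All ambient surfaces are smooth, projective and geometrically irreducible.**

### Real and complex entropy

The entropy of $f_{\mathbf C}$ is $\log\lambda(f)$, where $\lambda(f)$ is the spectral radius of $f^*$ on cohomology. One calls $f$ *loxodromic* if $\lambda(f)>1$. The ratio $\mathsf h_{\rm top}(f_{\mathbf R})/\mathsf h_{\rm top}(f_{\mathbf C})$ can be $1$ on rational surfaces [BK]. On K3 surfaces it can exceed $1/2$ [Co], and it can be arbitrarily small [Mo]. Recently, Cao [Cao] constructed a K3 surface whose real locus consists of two tori on which a loxodromic automorphism acts by rotations. So the real locus may carry very little of the complex entropy. We ask instead whether it *determines* the complex dynamics.

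*Example.* Let $E=\mathbf C/(\mathbf Z\oplus(\frac12+iy)\mathbf Z)$ with $y>0$, and let $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $E\times E$. The real dynamics is the same Anosov map of $\mathbf R^2/\mathbf Z^2$ for every $y$, although these surfaces are in general not isogenous. Some exception is therefore unavoidable.

### Horseshoes and linear automorphisms

A *horseshoe* of $f$ is a compact invariant hyperbolic set, with stable and unstable bundles of complex rank one, on which $f$ is conjugate to the full shift on $q\ge2$ symbols. If $\mathsf h_{\rm top}(f_{\mathbf R})>0$, Katok's theorem [KH, S.5.9] provides a horseshoe of an iterate inside $X(\mathbf R)$.

**Definition.** A loxodromic automorphism is *linear* if all the periodic points that belong to horseshoes of its iterates, real or not, have the same pair of Lyapunov exponents.

Automorphisms of tori and their Kummer quotients are linear. Non-linearity is an open condition, and two periodic orbits suffice to check it.

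*Remark.* By Katok's theorem, the exponents of a linear automorphism are those of its measure of maximal entropy. The unstable one is then at least $\frac12\log\lambda(f)$. Hence $f$ is non-linear whenever
$$\mathsf h_{\rm top}(f_{\mathbf R})>0\quad\text{and}\quad \lim_{n\to\infty}\tfrac1n\log\|Df^n_{\mathbf R}\|_\infty<\tfrac12\,\mathsf h_{\rm top}(f_{\mathbf C}).$$
The second inequality holds near the degenerate member of Moncet's family of $(2,2,2)$ surfaces. We expect every linear automorphism to be a Kummer example, by analogy with Zdunik's theorem [Zd], but this is not proved here.

### Rigidity of the real dynamics

A *correspondence* between $X$ and $Y$ is an irreducible two-dimensional subvariety of $X\times Y$ that maps onto both factors.

**Theorem A.** *Let $f$ and $g$ be automorphisms of real algebraic surfaces $X$ and $Y$. Let $S\subset X(\mathbf R)$ and $S'\subset Y(\mathbf R)$ be invariant unions of connected components, and let $h:S\to S'$ be a $\mathcal C^1$ diffeomorphism with $h\circ f=g\circ h$. Assume that $\mathsf h_{\rm top}(f_{|S})>0$ and that $f$ is not linear.*

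1. *For some $N\ge1$, there is a real correspondence $W\subset X\times Y$ invariant under $f^N\times g^N$. In particular $\mathsf h_{\rm top}(f_{\mathbf C})=\mathsf h_{\rm top}(g_{\mathbf C})$.*
2. *If $S$ is connected and $h$ is real-analytic, one can take $N=1$, and $W$ contains the graph of $h$.*

**Corollary 1.** *Assume in addition that $X$ and $Y$ are K3 surfaces on which $f$ and $g$ have no periodic curve. Then $f^N$ and $g^N$ are conjugate by a real isomorphism $X\to Y$. In case (2), $h$ itself is the restriction of such an isomorphism.*

In that situation, every real-analytic diffeomorphism of a connected $S$ that commutes with $f$ comes from an automorphism of $X$. In Cao's example, where the real entropy vanishes, these diffeomorphisms include a continuous group of rotations.

### Rigidity of one horseshoe

Theorem A follows from a statement that requires neither a real structure nor a smooth conjugacy.

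**Theorem B.** *Let $f$ and $g$ be loxodromic automorphisms of complex surfaces $X$ and $Y$, and let $h:\Lambda_f\to\Lambda_g$ be a topological conjugacy between horseshoes. Assume that, whenever $p\in\Lambda_f$ and $f^n(p)=p$, the eigenvalues of $Df^n(p)$ and of $Dg^n(h(p))$ agree up to roots of unity. If $f$ is not linear, the Zariski closure of the graph of $h$ is a correspondence, invariant under $f\times g$.*

It also shows that invariant totally real surfaces of positive entropy come from real algebraic geometry.

**Corollary 2.** *Let $f$ be a non-linear loxodromic automorphism of a complex surface $X$. Let $\Sigma\subset X$ be a compact, connected, real-analytic, totally real invariant surface with $\mathsf h_{\rm top}(f_{|\Sigma})>0$. Then $\Sigma$ lies in a real algebraic set of dimension two. If $X$ is a K3 surface without periodic curves, $\Sigma$ is a component of the real locus of a real structure preserved by $f$.*

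For rational maps of one variable, the analogue of Theorem B combines Sullivan's rigidity of expanding repellers [Su] with Inou's extension theorem [In]; see Ji and Xie [JX]. Corollary 2 is a counterpart of the theorem of Eremenko and van Strien [EvS]. Inou's argument relies on non-invertibility and on uniformization, and neither is available here. For polynomial automorphisms of $\mathbf C^2$, Cantat and Dujardin have studied real-analytic conjugacies defined on all of $\mathbf C^2$ [CD1], and have obtained finiteness results from the full multiplier spectrum [CD2].

Our starting point is that an equality of multipliers survives Galois conjugation, which spreads a horseshoe over the whole complex surface. Huguin [Hu] combined this observation with Yuan's equidistribution theorem [Yu] to compute the *mean* of the exponents; see also [CD1]. We compute their *variance*. If the graph of $h$ is Zariski dense, the conjugates of $p$ and of $h(p)$ are uncorrelated at all times. Equality of the multipliers then forces the variance to vanish, and $f$ is linear.

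### Contents of the paper

Part I collects facts on currents, line bundles and heights. Part II proves that distant points of a conjugate periodic orbit are nearly independent. It rests on a quantitative equidistribution theorem (§2) and on a bound for the part of a horseshoe met by a hypersurface (§3). Part III studies the unstable expansion (§4), proves Theorem B (§5), and deduces the statements about real loci (§6).

The letters $C$ and $c$ denote positive constants that may change from line to line. They never depend on the indices $n,m,k,\ell$, on $\varepsilon$, or on a test function.

# Part I. Preliminaries

## 1. Automorphisms of a projective surface

### 1.1. Invariant currents

Let $f$ be a loxodromic automorphism of a complex surface $X$. Put $\lambda=\lambda(f)$ and fix a Kähler form $\kappa$. We use the following known facts.

**(P1)** The action of $f^*$ on $H^{1,1}$ is semisimple. It has simple eigenvalues $\lambda^{\pm1}$ with nef eigenvectors $\theta^\pm$, and its other eigenvalues have modulus $1$. An irreducible curve is periodic if and only if it is orthogonal to $\theta^+$ and $\theta^-$. There are finitely many such curves, and their union is denoted ${\sf CP}(f)$ [Mo, Ch. 2].

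**(P2)** The class $\theta^\pm$ contains a unique closed positive current $T^\pm$, which has Hölder potentials [Mo, Ch. 4]. We normalize so that $\mu=T^+\wedge T^-$ is a probability measure. It is invariant, mixing, hyperbolic of saddle type, and gives no mass to curves [Ca1, Ca2, Du].

**(P3)** The fixed points of $f^n$ outside ${\sf CP}(f)$ equidistribute towards $\mu$ as $n\to\infty$ (see [DS, Theorem 5.6]).

**(P4)** On some open set there are uniformly laminar currents
$$S^+=\int[\Delta^s_a]\,da\le T^+,\qquad S^-=\int[\Delta^u_b]\,db\le T^-,$$
made of Pesin local stable and unstable manifolds, with $S^+\wedge S^-\ne0$. They have continuous potentials. Their products with curves, and with iterates of one another, are computed by intersecting the discs [BLS, §§6, 8], [Ca1, Du].

**(P5)** If $D$ is a holomorphic disc and $\psi\ge0$ is a cutoff function on $D$, the currents $R_n=\lambda^{-n}f^n_*(\psi[D])$ converge to $\big(\int\psi\,T^+\wedge[D]\big)\,T^-$. The masses of $dR_n$ and $dd^cR_n$ tend to $0$ [Ca1, Ca2].

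### 1.2. Sections along an orbit

For a line bundle $L$, put $L_m=\sum_{|j|\le m}f^{j*}L$.

**Lemma 1.1.** *There is a very ample $L$ with the following properties.*

1. *The space $H^0(L_m)$ is spanned by the products $\prod_{|j|\le m}f^{j*}\sigma_j$, with $\sigma_j\in H^0(L)$.*
2. *For $m$ large and $k\geq1$, one has $h^0(L_m)\asymp\lambda^{2m}$ and $h^0(L_m-kL)\ge(1-Ck\lambda^{-m})\,h^0(L_m)$.*

*Proof.* Apply Fujita's vanishing theorem [La, 1.4.35] to $\mathcal O_X$ and to the ideal of the diagonal in $X\times X$. We obtain a very ample $A$ such that, for all nef $N,N'$, the bundle $A+N$ has no higher cohomology and the map
$$H^0(A+N)\otimes H^0(A+N')\to H^0(2A+N+N')$$
is onto. Let $L$ be a multiple of $A$ such that $f_*L-A$ is nef. To multiply the sections of $\sum_{i=-m}^{j-1}f^{i*}L$ by those of $f^{j*}L$, apply $f^j_*$. Both bundles become $A$ plus a nef bundle, so (1) follows by induction.

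By (P1), $L_m^2\asymp\lambda^{2m}$ and $L_m\cdot L\asymp\lambda^m$. Riemann–Roch gives $h^0(L_m)=\chi(L_m)\asymp\lambda^{2m}$. For the last inequality we may assume $k\le c\lambda^m$. Then $(K_X-L_m+kL)\cdot L<0$, so $h^2(L_m-kL)=0$ and
$$h^0(L_m-kL)\ge\chi(L_m-kL)\ge\chi(L_m)-Ck\lambda^m.\qquad\square$$

### 1.3. Conjugates and heights

Fix two loxodromic automorphisms $(X,f)$ and $(Y,g)$, and embed both surfaces using Lemma 1.1. Let $K\subset\mathbf C$ be a finitely generated field over which these data, and the divisors used below, are defined.

Adjoin $i$ and the real and imaginary parts of the generators. Then $K$ has a real transcendence basis, and the substitution $b\mapsto(b-i)/(b+i)$ gives a transcendence basis $t_1,\dots,t_e$ of numbers of modulus $1$. Let $T$ be the set of embeddings $\tau:K\to\mathbf C$ with $|\tau(t_j)|=1$ for all $j$. It maps with finite fibres to the unit torus. We equip it with the probability measure given by Haar measure on the torus and uniform measure on the fibres.

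We view $T$ inside the complex points of a $\mathbf Q$-variety with function field $K$. The inclusion $\iota:K\subset\mathbf C$ is a generic point of this variety. Hence every neighbourhood of $\iota$ has positive measure in $T$. Near $\iota$, the conjugates $(X_\tau,f_\tau)$ and $(Y_\tau,g_\tau)$ belong to smooth holomorphic families.

The field $\mathbf Q(t_1,\dots,t_e)$ satisfies a product formula. The archimedean absolute values are the evaluations at points of the torus, integrated against Haar measure. The others are the Gauss norms and the absolute values ${\rm M}(P)^{-{\rm ord}_P}$, where $P$ is a primitive irreducible polynomial with Mahler measure ${\rm M}(P)$. This formula extends to finite extensions and defines a height $\operatorname{ht}$ on $\mathbf P^a(\overline K)$ that obeys Weil's height machine [Mw, CM]. For $e=0$ it is the usual height.

**Lemma 1.2.** *The periodic points of $f$ outside ${\sf CP}(f)$ are defined over $\overline K$ and have bounded height.*

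*Proof.* They are isolated fixed points of iterates, hence algebraic over $K$. Kawaguchi [Ka] constructs $\mathbf R$-divisors $D$ and $E$ such that $f^*D+f_*D\sim(\lambda+\lambda^{-1})D$, the divisor $E$ is effective and supported on ${\sf CP}(f)$, and $D-E$ is ample. Thus
$$\operatorname{ht}_D\circ f+\operatorname{ht}_D\circ f^{-1}=(\lambda+\lambda^{-1})\operatorname{ht}_D+O(1).$$
Evaluate this at the point of a periodic orbit where $\operatorname{ht}_D$ is largest. We get $\operatorname{ht}_D\le C$ on all periodic points. Since $\operatorname{ht}_E\ge-C$ outside ${\sf CP}(f)$, the lemma follows. $\square$

# Part II. Galois conjugates of a horseshoe

## 2. Quantitative equidistribution

We prove that the conjugates of a periodic point are equidistributed with precision $\varepsilon$, unless the point lies on a hypersurface of degree polynomial in $1/\varepsilon$. Yap [Ya] proved a statement of this shape for polarized endomorphisms over number fields; see also [DY]. Our proof uses Vandermonde determinants, in the spirit of the theory of Fekete points [BBW].

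### 2.1. Statement

Let $(Z,F)$ be $(X\times X,f\times f)$ or $(X\times Y,f\times g)$, with its Segre embedding in $\mathbf P^a$. Fix a Borel set $T_0\subset T$ of positive measure, and normalize the measure on it.

A *test function* is a Borel family $\varphi=(\varphi_\tau)_{\tau\in T_0}$ of real functions on the $Z_\tau(\mathbf C)$. It is *$R$-admissible* if $|\varphi|\le1$ and each $\varphi_\tau$ is $R$-Lipschitz for the Fubini–Study distance.

For $z\in Z(\overline K)$, let $\langle\varphi\rangle_z$ be the mean of $\varphi_\tau(\sigma z)$. Here $\tau$ is drawn from $T_0$, and $\sigma$ is a uniformly chosen extension of $\tau$ to a finite extension of $K$ over which $z$ is defined. Let $\langle\varphi\rangle_\mu$ be the mean over $T_0$ of the integral of $\varphi_\tau$ against the product of the two measures of (P2). These measures depend measurably on $\tau$ by (P3).

**Theorem 2.1.** *For every $1$-admissible $\varphi$ and every $0<\varepsilon\le\frac12$, there is a hypersurface $H\subset Z$ of degree at most $\varepsilon^{-C}$ such that*
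$$|\langle\varphi\rangle_z-\langle\varphi\rangle_\mu|\le C\varepsilon$$
*for all periodic points $z\in Z(\overline K)\setminus H$.*

### 2.2. Vandermonde determinants

Put $M=\mathcal O_Z(1)$, $\mathcal L=\sum_{|j|\le m}F^{j*}M$ and $k=\lceil\varepsilon^{-3}\rceil$. Consider the spaces
$$V=H^0(Z,\mathcal L),\qquad V'=H^0(Z,\mathcal L-kM),$$
of dimensions $N$ and $N'$. By Lemma 1.1 we can choose $m\le C\log(1/\varepsilon)$ so that $N'\ge(1-\varepsilon^2)N$. Then $N$, and the degree of the divisors of $|\mathcal L|$, are at most $\varepsilon^{-C}$.

The same lemma gives a basis $s_1,\dots,s_N$ of $V$ made of monomials $\prod_{|j|\le m}x_{i_j}\circ F^j$ in the homogeneous coordinates. For the metric induced by Fubini–Study, $\|s_i\|\le1$. For a configuration $\mathbf a=(a_1,\dots,a_N)$ in $Z_\tau(\mathbf C)$, set
$$\eta(\mathbf a)=N\log N-\log\|\det(s_i(a_l))\|\in[0,+\infty].$$

Let $\mathcal P\subset Z(\overline K)$ be the set of periodic points whose two coordinates avoid the periodic curves.

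**Lemma 2.2.** *If $\mathbf a\in\mathcal P^N$ has nonzero determinant, the mean of $\eta(\sigma\mathbf a)$ is at most $CN\log(1/\varepsilon)$.*

*Proof.* Choose homogeneous coordinates for the points $F^ja_l$, and let $\Delta\ne0$ be the resulting value of the determinant. For an absolute value $v$, put
$$\delta_v=|\Delta|_v\Big/\prod_{j,l}\max_i|x_i(F^ja_l)|_v.$$
By the product formula and Lemma 1.2, the integral of $\log\delta_v$ over all $v$ equals $-\sum\operatorname{ht}(F^ja_l)\ge-CN(m+1)$. The non-archimedean terms are nonpositive. So the archimedean integral is at least $-CN(m+1)$.

Replacing maximum norms by Euclidean norms costs $CN(m+1)$. This gives the bound for the mean over $T$. Since $\eta\ge0$, restricting to $T_0$ only changes the constant. $\square$

**Lemma 2.3.** *For any two configurations $\mathbf a,\mathbf b$ in $Z_\tau(\mathbf C)$,*
$$\Big|\frac1N\sum_l\varphi_\tau(a_l)-\frac1N\sum_l\varphi_\tau(b_l)\Big|\le C\varepsilon+C\varepsilon^2\,\frac{\eta(\mathbf a)+\eta(\mathbf b)}N.$$

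*Proof.* We drop $\tau$ and assume that both $\eta$'s are finite. Declare the basis $(s_i)$ orthonormal, and fix a basis $(s'_i)$ of $V'$. For a nonzero $Q\in H^0(kM)$, put
$$\Theta(Q)=\log\|Qs'_1\wedge\dots\wedge Qs'_{N'}\|.$$
This number does not involve any configuration.

The evaluation map $V\to\bigoplus_l\mathcal L_{a_l}$ has norm at most $N$, and its determinant has modulus $N^Ne^{-\eta(\mathbf a)}$. It therefore multiplies volumes in the subspace $QV'$ by a factor $J$ with $N^{N'}e^{-\eta(\mathbf a)}\le J\le N^{N'}$. The Cauchy–Binet formula reads
$$J^2e^{2\Theta(Q)}=\sum_{|I|=N'}w_I^2\prod_{l\in I}\|Q(a_l)\|^2,\qquad w_I=\|\det(s'_i(a_l))_{l\in I}\|.$$
There are at most $2^N$ terms, so
$$\Theta(Q)=\max_I\Big(\log w_I+\sum_{l\in I}\log\|Q(a_l)\|\Big)+O\big(\eta(\mathbf a)+N\log N\big).\tag{2.1}$$

We apply this to random sections. Let $E\subset Z(\mathbf C)$ be an $\varepsilon$-dense set of at most $\varepsilon^{-C}$ points. For $y\in E$, let $\ell_y$ be a linear form with $\|\ell_y(z)\|=\cos d(y,z)$. With independent standard complex Gaussian variables $\zeta_y$, and for $s\in\{0,1\}$, define
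$$Q_s=\sum_{y\in E}\zeta_y\,e^{sk\varepsilon\varphi(y)}\ell_y^k.$$
At each point $z$ we have $\log\|Q_s(z)\|=k\psi_s(z)+\log|\zeta|$, where $\zeta$ is a standard Gaussian variable and
$$\psi_s(z)=\frac1{2k}\log\sum_{y\in E}e^{2sk\varepsilon\varphi(y)}\cos^{2k}d(y,z).$$
We claim that $|\psi_s-s\varepsilon\varphi|\le C\varepsilon^2$. For the upper bound, use $\varepsilon d+\log\cos d\le\varepsilon^2/2$ and $\log|E|\le Ck\varepsilon^2$. For the lower bound, keep one term with $d(y,z)\le\varepsilon$.

A set $I$ in (2.1) omits at most $\varepsilon^2N$ indices, and $|\log|\zeta||$ has finite mean. Taking expectations, we find
$$\mathbf E\,\Theta(Q_s)=\max_I\log w_I+sk\varepsilon\sum_{l=1}^N\varphi(a_l)+O\big(\eta(\mathbf a)+N\log N+k\varepsilon^2N\big).$$
Subtract the case $s=0$ from the case $s=1$, and divide by $k\varepsilon N\ge\varepsilon^{-2}N$. The mean of $\varphi$ on $\mathbf a$ equals a number independent of $\mathbf a$, up to $O(\varepsilon+\varepsilon^2\eta(\mathbf a)/N)$. $\square$

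### 2.3. Proof of Theorem 2.1

Let $\mathcal P_n\subset\mathcal P$ be the finite Galois-invariant set of points fixed by $F^n$. By (P3) and dominated convergence, the mean of $\langle\varphi\rangle_z$ over $\mathcal P_n$ tends to $\langle\varphi\rangle_\mu$. By (P2) and (P3), the proportion of $\mathcal P_n$ on a given hypersurface tends to $0$. Hence the points $z\in\mathcal P$ with $\langle\varphi\rangle_z\le\langle\varphi\rangle_\mu+\varepsilon$ are Zariski dense. Among them we find a configuration $\mathbf b$ with nonzero determinant.

Suppose that the points $z\in\mathcal P$ with $\langle\varphi\rangle_z>\langle\varphi\rangle_\mu+C_1\varepsilon$ lie on no divisor of $|\mathcal L|$. They then contain a configuration $\mathbf a$ with nonzero determinant. Average Lemma 2.3 over the pairs $(\sigma\mathbf a,\sigma\mathbf b)$ and use Lemma 2.2. This gives $(C_1-1)\varepsilon\le C\varepsilon$, which is false for $C_1$ large.

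These points therefore lie on a divisor of $|\mathcal L|$. The same holds with $-\varphi$ in place of $\varphi$. Take for $H$ the union of the two divisors and of the preimages of the periodic curves. $\square$

## 3. Horseshoes and hypersurfaces

We now show that few periodic points of a horseshoe fall on the hypersurfaces of Theorem 2.1.

### 3.1. Counting cylinders

**Proposition 3.1.** *Let $\Lambda_1,\Lambda_2$ be horseshoes with $q$ symbols in the two factors of $Z$. There is an integer $r$ with the following property. If $H\subset Z$ is a hypersurface of degree at most $D$ and $m\ge1$, the proportion of pairs of words $(w,w')$, indexed by $[-m-r,m+r]$, for which $H$ meets the product of the cylinders $[w]\times[w']$ is at most $CDm\,q^{-m}$.*

*Proof.* We first set up the usual cross coordinates on a horseshoe. For $r$ large, attach to each word indexed by $[-r,r]$ a small holomorphic chart $\mathbf D^2$, adapted to the unstable and stable directions. We require that:

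- the cylinder of the word lies in $\frac14\mathbf D^2$;
- charts with different central letters are disjoint;
- in consecutive charts, the automorphism is $\mathcal C^1$-close to a diagonal map expanding the first coordinate and contracting the second.

A word $w$ indexed by $[-m-r,m+r]$ determines a chain of charts, indexed by $[-m,m]$. By the graph transform, for each $(z_1,z_2)\in\mathbf D^2$ there is a unique orbit segment through this chain with first coordinate $z_1$ at time $m$ and second coordinate $z_2$ at time $-m$. Let $\Phi_w(z_1,z_2)$ be its point at time $0$. The map $\Phi_w$ is holomorphic and injective, its Jacobian is at least $e^{-Cm}$, and $[w]\subset\Phi_w(\frac14\mathbf D^2)$.

Fix $z_2$ and the letters $w_j$ with $j\le r$, and let the last $m$ letters vary. The discs $\Phi_w(\mathbf D\times\{z_2\})$ all lie in one horizontal graph $\Gamma$ over $\mathbf D$, above a fixed smaller disc $\mathbf D_\theta$. A point belongs to at most $q^r$ of them, since its orbit determines the letters up to time $m$. The symmetric statement holds for $z_1$ and the first $m$ letters.

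Now choose a form $P$ of degree $D$ vanishing on $H$, normalized by $\sup_Z\|P\|=1$. Put $\Phi=\Phi_w\times\Phi_{w'}:\mathbf D^4\to Z$. Skoda's uniform integrability theorem [GZ] gives $\int_Z\|P\|^{-c/D}\le C$. With the Jacobian bound and Jensen's inequality, we obtain
$$\int_{\mathbf D^4}\big|\log\|P\circ\Phi\|\big|\le CDm.\tag{3.1}$$

Let $v(w,w')$ be the volume of the zero divisor of $P\circ\Phi$ in $\frac12\mathbf D^4$. If $H$ meets $[w]\times[w']$, Lelong's inequality gives $v(w,w')\ge c$. Moreover $v=v_1+\dots+v_4$, where $v_i$ is the number of zeros in the variable $z_i$, integrated over the other three variables.

Consider $v_1$, and fix everything except $z_1$ and the last $m$ letters of $w$. As these letters vary, the total number of zeros is at most $q^r$ times the number of zeros of $P$ on $\Gamma\times\{\Phi_{w'}(z_3,z_4)\}$ above $\mathbf D_\theta$. By Jensen's formula, this is at most $C(D+|\log\|P(\zeta)\||)$, for any point $\zeta$ of that disc above $\mathbf D_\theta$.

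Take $\zeta=\Phi(z)$ for one choice of the last letters, and integrate in $z$. By (3.1), the sum of $v_1$ over the last $m$ letters is at most $CDm$. There are $Cq^{3m}$ choices for the remaining letters. The other three variables are treated in the same way. Therefore
$$\sum_{w,w'}v(w,w')\le CDm\,q^{3m},$$
whereas there are at least $q^{4m}$ pairs of words. $\square$

Taking for $H$ the preimage of a curve shows that **every horseshoe is Zariski dense**.

### 3.2. Independence at distant times

Let $h:\Lambda_f\to\Lambda_g$ be a conjugacy, and code $\Lambda_g$ through $h$. Choose $p$ uniformly among the $q^n$ fixed points of $f^n$ in $\Lambda_f$. Both $p$ and $h(p)$ are saddles, so they are defined over $\overline K$. Draw $\tau$ and $\sigma$ as in §2.1, and set
$$x=\sigma(p)\in X_\tau,\qquad y=\sigma(h(p))\in Y_\tau.$$
We write $\mathbf P_n$ and $\mathbf E_n$ for probability and expectation, and usually omit the index $\tau$. The law of $(\tau,x,y)$ is invariant under $f\times g$.

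**Corollary 3.2.** *There is $c_0>0$ such that, if $|k|\le n/2$ and $\varphi$ is $e^{c_0|k|}$-admissible on $X\times Y$, then*
$$|\mathbf E_n\,\varphi(x,g^ky)-\langle\varphi\rangle_\mu|\le Ce^{-c_0|k|}.$$
*The same holds on $X\times X$ for the pair $(x,f^kx)$.*

*Proof.* We may assume that $|k|$ is large. Apply Theorem 2.1 to $e^{-c_0|k|}\varphi$ with $\varepsilon=e^{-2c_0|k|}$. Put $m=\lfloor|k|/2\rfloor-r-1$. The windows of radius $m+r$ about $0$ and $k$ are disjoint modulo $n$, so the words that $p$ spells in them are independent and uniform.

By Proposition 3.1, the proportion of $p$ with $(p,g^kh(p))\in H$ is at most $Ce^{2Cc_0|k|}|k|\,q^{-|k|/2}$. This is $O(e^{-c_0|k|})$ if $c_0$ is small. The other points satisfy the estimate by Theorem 2.1. $\square$

With $k=\lfloor n/2\rfloor$ and functions of one variable, the corollary shows that $x$ and $y$ are each equidistributed at an exponential rate.

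# Part III. Lyapunov exponents and rigidity

## 4. Expansion in the unstable direction

This section concerns a single loxodromic automorphism. We approximate its unstable expansion by Lipschitz functions, and then determine what happens when this expansion is cohomologous to a constant.

### 4.1. A deviation estimate

Put $\gamma_m(x)=\|Df^m(x)\|\,\|Df^m(x)^{-1}\|$.

**Proposition 4.1.** *One has $\mu\{\gamma_m<\lambda^{m/2}\}\le Ce^{-cm}$.*

*Proof.* By symmetry between $f$ and $f^{-1}$, and by invariance of $\mu$, it suffices to bound the measure of the open set
$$O=\{x:\|Df^m(f^{-m}x)\|<\lambda^{m/4}\}.$$
Let $\Gamma$ be a smooth ample curve and $\Gamma_j=f^j(\Gamma)$. By (P1) and (P2), the measures $\lambda^{-j}T^+\wedge[\Gamma_j]$ converge to a positive multiple of $\mu$.

For $j\ge m$, let $\rho$ and $\rho'$ be the restrictions of $\kappa$ and $(f^{-m})^*\kappa$ to $\Gamma_j$. Their areas are $O(\lambda^j)$ and $O(\lambda^{j-m})$. Consider the function
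$$\Psi=\log(1+\lambda^{m/2}\rho'/\rho).$$
It is nonnegative, and at least $\log2$ on $O\cap\Gamma_j$.

The Gauss curvature of a complex curve in $X$ is bounded above. Identifying metrics with their local densities, we get $dd^c\log\rho\ge-C\rho$ and $dd^c\log\rho'\ge-C\rho'$. It follows that
$$dd^c\log(\rho+\lambda^{m/2}\rho')\ge-C(\rho+\rho').$$
The integral of each of these curvature forms depends only on the genus of $\Gamma$. Hence $\int_{\Gamma_j}|dd^c\Psi|\le C\lambda^j$.

Write $T^+=\kappa^++dd^cw$, with $\kappa^+$ smooth and $w$ Hölder of exponent $\alpha\le1$. Choose a smooth $w_\delta$ with $|w-w_\delta|\le C\delta^\alpha$ and $\|w_\delta\|_{\mathcal C^2}\le C\delta^{-2}$. Integrating by parts,
$$\int_{\Gamma_j}\Psi\,T^+\le C\delta^{-2}\int_{\Gamma_j}\Psi\rho+C\delta^\alpha\lambda^j\le C\lambda^j\big(\delta^{-2}\lambda^{-m/2}+\delta^\alpha\big).$$
Take $\delta=\lambda^{-m/8}$ and let $j\to\infty$. $\square$

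### 4.2. Approximation by Lipschitz functions

Define
$$\xi_\ell(x)=\log\frac{\|Df^{\ell+1}(f^{-\ell}x)\|}{\|Df^{\ell}(f^{-\ell}x)\|},\qquad\xi=\limsup_{\ell\to\infty}\xi_\ell.$$
These functions are uniformly bounded. The functions $\xi_\ell$ and $\log\gamma_\ell$ are $Ce^{C\ell}$-Lipschitz.

Divided by its norm, $Df^\ell(f^{-\ell}x)$ lies within $1/\gamma_\ell(f^{-\ell}x)$ of a map of rank one and norm one. Let $U_\ell(x)$ be the image of this map. Both $\xi_\ell(x)$ and $\xi_{\ell+1}(x)$ equal $\log\|Df_{|U_\ell(x)}\|$ up to $C/\gamma_\ell(f^{-\ell}x)$. Therefore
$$|\xi_{\ell+1}-\xi_\ell|\le C/(\gamma_\ell\circ f^{-\ell}),\tag{4.1}$$
and Proposition 4.1 gives
$$\int|\xi-\xi_\ell|\,d\mu\le Ce^{-c\ell}.\tag{4.2}$$

At $\mu$-almost every point, $U_\ell$ converges to the Oseledets direction $E^u$, so $\xi=\log\|Df_{|E^u}\|$. Likewise, suppose that $f^n(x)=x$ and that the eigenvalues of $Df^n(x)$ have distinct moduli. Then $U_\ell$ converges along the orbit to the dominant eigendirection, and
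$$\sum_{k\bmod n}\xi(f^kx)=\log\big(\text{spectral radius of }Df^n(x)\big).\tag{4.3}$$

### 4.3. Coboundaries

The next statement is a version of Livšic's theorem.

**Proposition 4.2.** *Suppose that $\xi-\chi=v\circ f-v$ holds $\mu$-almost everywhere, for a constant $\chi$ and a measurable function $v$. Then every periodic point $p$ in a horseshoe of an iterate of $f$ has unstable exponent $\chi$.*

*Proof.* We first connect $p$ with the discs of (P4). Let $D$ be a local unstable disc at $p$, and let $\psi$ be a cutoff function equal to $1$ near $p$. Write $\kappa=a_0T^++\beta+dd^cw$, with $w$ continuous and $\beta$ a smooth closed form orthogonal to $\theta^-$. On the orthogonal of $\theta^-$, the positive powers of $f^*$ are bounded. Hence $f^{n*}\beta=\beta_n+dd^cw_n$, with $\beta_n$ bounded and $\|w_n\|_\infty=O(n)$. It follows that
$$\int_D\psi\,f^{n*}\kappa=a_0\lambda^n\int\psi\,T^+\wedge[D]+O(n).$$
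The left side grows exponentially, because $p$ lies in a horseshoe. So the limit in (P5) is a positive multiple of $T^-$.

Since $S^+$ has continuous potentials and $S^+\wedge T^-\ne0$, we get $S^+\wedge f^n_*(\psi[D])\ne0$ for large $n$. Thus $W^u(p)$ meets a set of discs $\Delta^s_a$ of positive measure. Tangencies involve only countably many discs [BLS, Lemma 6.4], so almost all these intersections are transverse. Similarly, $W^s(p)$ meets transversally a set of discs $\Delta^u_b$ of positive measure.

Choose $R$ with $\mu\{|v|\le R\}>1/2$. Let $G$ be an invariant set of full measure on which:

- the points are Oseledets regular and the coboundary equation holds;
- forward and backward orbits visit $\{|v|\le R\}$ with frequency greater than $1/2$.

We have $S^+\wedge f^n_*S^-\le\lambda^n\mu$. By (P4), for almost every $(a,b)$, all isolated points of $\Delta^s_a\cap f^n(\Delta^u_b)$ lie in $G$, for every $n\ge0$. Fix such a pair, with $\Delta^s_a$ meeting $W^u(p)$ transversally and $\Delta^u_b$ meeting $W^s(p)$ transversally.

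Let $n$ be a large multiple of the period of $p$. The inclination lemma gives $x_n\in\Delta^u_b$ with $y_n=f^n(x_n)\in\Delta^s_a$. These points converge to the two transverse intersections. The direction $E^u(x_n)$ is tangent to $\Delta^u_b$, the direction $E^u(y_n)$ is uniformly transverse to $\Delta^s_a$, and
$$\log\|Df^n_{|E^u(x_n)}\|=n\chi^u(p)+o(n).$$
All the $x_n$ and $y_n$ belong to $G$. Therefore
$$v(y_n)-v(x_n)=n(\chi^u(p)-\chi)+o(n).$$

It remains to bound $v(x_n)$ and $v(y_n)$. The distortion estimates along Pesin manifolds [BP] give, uniformly in $n,n'$ and $j\ge0$,
$$\log\|Df^{-j}_{|E^u(x_n)}\|-\log\|Df^{-j}_{|E^u(x_{n'})}\|=O(1),$$
$$\log\|Df^{j}_{|E^u(y_n)}\|-\log\|Df^{j}_{|E^u(y_{n'})}\|=O(1).$$
The first line and the coboundary equation yield
$$v(x_n)-v(x_{n'})=v(f^{-j}x_n)-v(f^{-j}x_{n'})+O(1).$$
For some $j$, both points on the right belong to $\{|v|\le R\}$. Hence $v(x_n)$ is bounded. The second line bounds $v(y_n)$ in the same way. We conclude that $\chi^u(p)=\chi$. $\square$

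## 5. Proof of Theorem B

### 5.1. The Zariski closure of the graph

Let $\nu$ be the uniform Bernoulli measure, transported to the graph of $h$, and put $F=f\times g$.

**Lemma 5.1.** *Either the Zariski closure of the graph is an invariant correspondence, or $\nu$ gives zero mass to every hypersurface.*

*Proof.* Among the irreducible subvarieties of $X\times Y$ of positive measure, choose $W$ of minimal dimension. Distinct iterates of $W$ meet in sets of measure zero, so $W$ is periodic. As $\nu$ is mixing, $\nu(W)=1$. Thus $W$ is the Zariski closure of the graph, and it is invariant. It maps onto both factors, because horseshoes are Zariski dense. If $\dim W=2$ or $4$, we are done.

Suppose that $\dim W=3$. For general $y$, the slice $W_y\subset X$ is an effective divisor, whose class is independent of $y$ and fixed by $f^*$. This class is orthogonal to the nef classes $\theta^\pm$, so each of its components is too. By (P1), $W_y\subset{\sf CP}(f)$. This is incompatible with $W$ mapping onto $X$. $\square$

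From now on we assume that $\nu$ charges no hypersurface, and seek a contradiction.

### 5.2. Choice of the conjugates

Since $f$ is not linear, two periodic points in horseshoes of its iterates have different exponents. Replacing $f$ and $g$ by their inverses if necessary, we assume that the unstable exponents differ.

Horseshoes persist under perturbation, so this remains true for $f_\tau$ when $\tau$ lies in a small compact neighbourhood of $\iota$. On this neighbourhood, the bounds and Lipschitz constants of §4.2 are uniform. Inside it, choose $T_0$ of positive measure on which Proposition 4.1 holds for $f_\tau$ and $g_\tau$ with fixed constants $C$ and $c$.

**Lemma 5.2.** *With $\mathbf P_n$-probability $1-O(n^{-10})$, the eigenvalues of $Df^n(x)$ have distinct moduli. Moreover, for all $\ell$,*
$$\mathbf E_n|\xi(x)-\xi_\ell(x)|\le C(e^{-c\ell}+n^{-10}).$$
*The same holds for $g$ and $y$.*

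*Proof.* Apply the one-variable case of Corollary 3.2 to the function $\min(1,\log^+(\lambda^{m/2}/\gamma_m))$. With Proposition 4.1, this gives a constant $c_1>0$ such that
$$\mathbf P_n\{\gamma_m(x)<\lambda^{m/2}/e\}\le Ce^{-cm}\qquad(m\le c_1n).\tag{5.1}$$
Let $\ell_n=\lceil(\log n)^2\rceil$. Let $G_n$ be the event that $\gamma_m(f^jx)\ge\lambda^{m/2}/e$ for all $j$ and all $m\in[\ell_n,c_1n]$. By invariance, periodicity and (5.1), its complement has probability $O(n^{-10})$.

The conformal classes of Hermitian metrics on $T_xX$ form a hyperbolic $3$-space. Let $o_j$ be the class of $f^{j*}\kappa$, so that $d(o_i,o_j)=\log\gamma_{j-i}(f^ix)$ for $i\le j$. Rescale the distance by $1/\ell_n$; this only improves the hyperbolicity constant.

On $G_n$, the sequence $(o_{j\ell_n})_j$ is a quasi-geodesic with fixed constants on every interval of length $c_1n/\ell_n$. This length tends to infinity. By the local-to-global principle [CDP, Ch. 3], the sequence is a global quasi-geodesic for $n$ large, with constants independent of $n$. Hence
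$$\log\gamma_m(f^jx)\ge cm-C\ell_n\quad\text{for all }j\text{ and }m\ge0.$$
Together with the definition of $G_n$, this gives $\gamma_m(f^jx)\ge e^{cm}$ for all $j$ and all $m\ge\ell_n$, with a smaller $c$.

In particular, the eigenvalues have distinct moduli on $G_n$. To estimate $\xi-\xi_\ell$, sum (4.1) over $m\ge\ell$. Use (5.1) for $m<\ell_n$, and the last inequality for $m\ge\ell_n$. The complement of $G_n$ contributes $O(n^{-10})$, since $\xi$ and $\xi_\ell$ are bounded. $\square$

### 5.3. Vanishing of the variance

Put $\chi_\tau=\int\xi\,d\mu_\tau$, and define the centred functions
$$u=\xi-\chi_\tau,\qquad u_\ell=\xi_\ell-\int\xi_\ell\,d\mu_\tau.$$
Define $\chi'_\tau$, $u'$ and $u'_\ell$ in the same way for $g$. For $-n/2<k\le n/2$, set
$$A_n(k)=\mathbf E_n[u(x)\,u(f^kx)],\qquad B_n(k)=\mathbf E_n[u(x)\,u'(g^ky)].$$

*Step 1: the correlations decay uniformly in $n$.* Replace $u$ and $u'$ by $u_\ell$ and $u'_\ell$, where $\ell=\lfloor c_2|k|\rfloor$ and $c_2$ is small. The error is controlled by Lemma 5.2 and (4.2). The new test functions are $e^{c_0|k|}$-admissible up to a constant factor, and they have mean zero for the product measures. Corollary 3.2 gives
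$$|A_n(k)|+|B_n(k)|\le C(e^{-c|k|}+n^{-10}).\tag{5.2}$$

*Step 2: their limits for fixed $k$.* Let $\bar\mu=\int_{T_0}\mu_\tau\,d\tau$. Equidistribution of $x$, applied to $u_\ell\cdot(u_\ell\circ f^k)$, shows that
$$A_n(k)\longrightarrow A(k):=\int u\cdot(u\circ f^k)\,d\bar\mu.$$
For $B_n(k)$, fix $\ell$ and $\varepsilon$, and apply Theorem 2.1 to a multiple of $u_\ell\otimes(u'_\ell\circ g^k)$. The hypersurface $H$ does not depend on $n$. The pairs $(p,h(p))$ equidistribute towards $\nu$, and $\nu(H)=0$. So the proportion of these pairs on $H$ tends to $0$. Letting $\varepsilon\to0$ and then $\ell\to\infty$, we obtain $B_n(k)\to0$.

*Step 3: equality of the multipliers.* An equality of eigenvalues up to roots of unity is preserved by $\sigma$. Hence $Df^n(x)$ and $Dg^n(y)$ have the same spectral radius. By (4.3) and Lemma 5.2, with probability $1-O(n^{-10})$,
$$\sum_{k\bmod n}u(f^kx)-\sum_{k\bmod n}u'(g^ky)=n(\chi'_\tau-\chi_\tau).$$
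On the remaining event both sides are $O(n)$. Multiply by $u(x)$ and take expectations.

On the right, $\mathbf E_n[(\chi'_\tau-\chi_\tau)u(x)]=O(n^{-10})$. To see this, replace $u$ by $u_\ell$, with $\ell$ a small multiple of $n$, and use the exponential equidistribution of $x$. Consequently
$$\sum_kA_n(k)-\sum_kB_n(k)\longrightarrow0.$$
By (5.2) and Step 2,
$$\sum_{k\in\mathbf Z}A(k)=0,\qquad|A(k)|\le Ce^{-c|k|}.$$

*Step 4: conclusion.* The Birkhoff sums of $u$ are now bounded in $L^2(\bar\mu)$, because
$$\Big\|\sum_{j=0}^{N-1}u\circ f^j\Big\|^2=\sum_{|k|<N}(N-|k|)A(k)=O(1).$$
A weak limit of their Cesàro means provides $v\in L^2(\bar\mu)$ with $u=v\circ f-v$. For almost every $\tau\in T_0$, Proposition 4.2 then applies to $f_\tau$. All periodic points in horseshoes of its iterates have the same unstable exponent. This contradicts the choice of $T_0$ and proves Theorem B. $\square$

## 6. Real loci

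### 6.1. Proof of Theorem A

Both automorphisms have positive entropy, so they are loxodromic. Katok's theorem gives a hyperbolic set $\Lambda\subset S$ on which some $f^N$ is conjugate to a full shift. As $h$ is a $\mathcal C^1$ diffeomorphism, $h(\Lambda)$ is hyperbolic for $g^N$, and corresponding periodic points have the same eigenvalues. Complexifying the stable and unstable bundles makes both sets horseshoes in our sense.

Theorem B yields a correspondence $W$ invariant under $f^N\times g^N$. It is real, being the Zariski closure of a set of real points.

The automorphism of $W$ lifts to the minimal resolution of its normalization. There, the pull-backs of $\theta^+_f$ and $\theta^+_g$ are eigenvectors with eigenvalues $\lambda(f)^N$ and $\lambda(g)^N$. By (P1) these numbers are equal. This proves (1).

For (2), observe that $\Lambda$ is not contained in a real-analytic curve. Indeed, at a point of $\Lambda$ where such a curve is smooth, it would be tangent to both the stable and the unstable direction. Hence an analytic function on the connected surface $S$ that vanishes on $\Lambda$ is zero, and the same holds for analytic sections of line bundles.

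Apply this to the equations of $W$ composed with $({\rm id},h)$. We find that $W$ is the Zariski closure of the whole graph of $h$. This graph is invariant under $f\times g$, so $W$ is too. $\square$

### 6.2. Proof of the corollaries

**Lemma 6.1.** *Let $W$ be a correspondence between two K3 surfaces, invariant under a pair of loxodromic automorphisms without periodic curves. Then $W$ is the graph of an isomorphism.*

*Proof.* The normalization of $X$ in the function field of $W$ is a finite cover, to which the automorphism lifts. By purity its branch locus is a curve. This curve is invariant, hence empty. Since $X$ is simply connected, $W\to X$ is birational, and so is $W\to Y$. Finally, a birational map between K3 surfaces is an isomorphism. $\square$

Corollary 1 follows from this lemma and Theorem A.

*Proof of Corollary 2.* Katok's theorem gives a horseshoe $\Lambda\subset\Sigma$ of some iterate $f^N$. Its multipliers are real, since $TX_{|\Sigma}=T\Sigma\otimes\mathbf C$. Apply Theorem B to $f^N$, to its complex conjugate on $\overline X$, and to the map $h(x)=\bar x$. We obtain a correspondence $W\subset X\times\overline X$. As in §6.1, it contains $(x,\bar x)$ for every $x\in\Sigma$.

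These points are real for the involution $(x,\bar y)\mapsto(y,\bar x)$, which preserves $W$. The real locus of $W$ has dimension at most two, and this gives the first assertion.

If $X$ is a K3 surface without periodic curves, Lemma 6.1 turns $W$ into an antiholomorphic automorphism $s$ that fixes $\Sigma$ pointwise. The holomorphic maps $s^2$ and $sfs^{-1}f^{-1}$ are the identity on $\Sigma$, hence on $X$. So $s$ is a real structure commuting with $f$. The compact connected surface $\Sigma$ is a component of its fixed locus. $\square$
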